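# Fibres of general projections and the Eisenbud–Goto conjecture for smooth varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^r$ be a smooth nondegenerate variety of dimension $n$, degree $d$ and codimension $e$, in characteristic zero. We prove the Eisenbud–Goto inequality $\operatorname{reg}X\le d-e+1$ whenever $e$ is large in terms of $n$. In every codimension we prove it up to an additive constant depending only on $n$. The starting point is a proof of the conjecture of Beheshti and Eisenbud that every fibre of a general projection $X\to\mathbf P^{n+c}$ has regularity at most $n/c+1$.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic zero. Throughout, $X\subset\mathbf P^r$ is a smooth irreducible nondegenerate variety of dimension $n$, degree $d$ and codimension $e\ge1$. We put $V=H^0(\mathcal O_{\mathbf P^r}(1))$. The regularity of a subscheme means that of its ideal sheaf. A *scroll* is a projective bundle over a smooth curve, embedded with linear fibres.

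The Eisenbud–Goto conjecture [EG] predicts
$$\operatorname{reg}X\le d-e+1.\tag{EG}$$
It is false for singular varieties [MP]. For smooth varieties the best previous results are the following.

* (EG) holds for curves [GLP], for surfaces [L1], and for threefolds with $r\ge9$ [R1] or $r=5$ [K1].
* It holds up to an additive constant for $n\le6$ (Kwak [K1, K2]).
* In arbitrary dimension, bounds of Mumford [BM] and Bertram–Ein–Lazarsfeld [BEL] were improved by Noma [N3] to $m(d-m)+1$, where $m=\min(e,n+1)$. Kwak and Park [KP] obtained $n(d-2)+1$ for $e\ge2$. Rathmann [Ra] gave bounds involving the whole Hilbert polynomial.
* One always has $\operatorname{reg}\mathcal O_X\le d-e$ [N2, KP].
* For scrolls over a curve of genus $g$, (EG) was stated by Bertin [Be]. The bound established by her method is $d-e+1+g(e-1)$; see Niu–Park [NP] and the discussion in [Ra].

Our main result is the sharp bound in every dimension, provided the codimension is large.

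**Theorem 1.** *There is an explicit function $e_0(n)=2^{O(\sqrt n)}$ such that* (EG) *holds whenever $e\ge e_0(n)$. More precisely:*

(a) *Every scroll satisfies* (EG), *in any codimension.*

(b) *For $n\ge3$ and $t\ge0$ there is an explicit $e_0(n,t)$ such that $\operatorname{reg}X\le d-e+1-t$ if $X$ is not a scroll and $e\ge e_0(n,t)$.*

Rational scrolls attain equality in (EG) [L1]. By (b), for $n\geq 3$ and large codimension, only scrolls can do so.

For the remaining codimensions, put
$$\mu=\mu(n)=\big\lfloor 3^{\sqrt n}\,(n+1)^{1+(6n)^{1/3}}\big\rfloor,\qquad C(n)=(n-2)(\mu+n).$$

**Theorem 2.** *For $n\ge3$ and every $e$, we have $\operatorname{reg}X\le d-e+1+C(n)$.*

We do not prove (EG) itself for general $X$ with $n\ge3$ and $e<e_0(n)$.

Both theorems rest on the next result. For a finite subscheme $Z\subset X$, let $\overline Z\subset Z$ be the subscheme defined by the integral closure of $I_{Z/X}$.

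**Theorem 3.** *Let $c\ge1$, and let $Z$ be any fibre of a general linear projection $X\to\mathbf P^{n+c}$. Then:*

1. $\deg\overline Z\le n/c+1$;
2. $\operatorname{reg}Z\le n/c+1$;
3. $\deg Z\le\sum_{p\in Z}\operatorname{mult}_p(I_{Z/X})\le\mu(n)$, *where* $\operatorname{mult}$ *is Hilbert–Samuel multiplicity.*

Part (2) is Conjecture 1.3 of Beheshti–Eisenbud [BE], who showed that it would be sharp. They bounded a deformation-theoretic invariant of $Z$ by $n/c+1$, extending Mather's bound on the number of points [Ma]. Examples of Lazarsfeld show that $\deg Z$ can be as large as $2^{(1-o(1))\sqrt n}$ [BE, §2], so (3) is optimal up to the constant in the exponent. Ran [R2] gave a sharper bound on $\deg Z$ under the hypothesis $r\ge2(n+c)$.

**Methods and credit.** The idea that genericity forces a module to be spanned by $n+c$ constant vectors comes from [BE]. We apply it to a module built from the Rees valuations of the fibre. Skoda's theorem then leads from $\overline Z$ back to $Z$.

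Theorem 2 follows by the vector bundle method of Lazarsfeld and Kwak. This implication was anticipated in [BE], with a constant depending on $n$ and $r$.

To remove the constant, we show that sections of $\omega_X(n-1)$ span a large positive subsheaf of Lazarsfeld's bundle, which is a subbundle outside a finite set. Scrolls have no such sections, and for them we refine the method of [GLP, Be].

## 2. Fibres of general projections

Let $N=n+c$. Let $l_0,\dots,l_N$ be linear forms whose coefficients are independent indeterminates, and let $K$ be an algebraic closure of the field these generate over $k$. The *generic projection* is the finite map
$$\pi=(l_0:\dots:l_N):X_K\to\mathbf P^N_K.$$

The invariants in Theorem 3 are constructible in families and unchanged by algebraically closed field extension. For integral closures, this follows by spreading out a log resolution and applying generic base change. So it suffices to treat the fibres of $\pi$ over $K$-points.

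### 2.1. The integral closure

Call a derivation $\delta$ of a discretely valued field *logarithmic* if $v(\delta g)\ge v(g)$ for all $g$. Equivalently, $\delta$ preserves the valuation ring and its maximal ideal.

**Lemma 2.1.** *Let $\Omega/\Omega_0$ be a finite extension of discretely valued fields of residue characteristic zero. A derivation $\delta$ of $\Omega$ that restricts to a logarithmic derivation of $\Omega_0$ is logarithmic.*

*Proof.* The derivation extends continuously to the completion of $\Omega_0$, and derivations extend uniquely to finite extensions. So we may assume both fields are complete. The extension is then an unramified one followed by a totally and tamely ramified one.

In the first step the valuation ring becomes $\mathcal O[\theta]$, where $P(\theta)=0$ and $P'(\theta)$ is a unit. Hence $\delta\theta$ is integral, and the uniformizer is unchanged. In the second step the ring becomes $\mathcal O[t]$, where $t^m$ is a uniformizer of $\mathcal O$. Then $\delta t/t=\delta(t^m)/(mt^m)$ is integral. ∎

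*Proof of Theorem 3(1).* Linear changes of the $l_i$ over $k$ preserve genericity. So we may assume $Z=\pi^{-1}(1:y_1:\dots:y_N)$, with $y_i\in K$. Let $R$ be the coordinate ring of $X_K\cap\{l_0\ne0\}$. The ideal of $Z$ is
$$I=(f_1,\dots,f_N),\qquad f_i=l_i/l_0-y_i.$$

Let $E$ range over the prime divisors lying over $Z$ in the normalized blow-up of $I$, and let $v=\operatorname{ord}_E$. Then
$$\overline I=\{g\in R: v(g)\ge v(I)\text{ for all these }v\}.$$
Each map $(f_1:\dots:f_N):E\to\mathbf P^{N-1}$ is finite. After a general change of $l_1,\dots,l_N$ over $k$, each map $(f_1:\dots:f_n):E\to\mathbf P^{n-1}$ is therefore finite and surjective.

It follows that $f_1,\dots,f_n$ are algebraically independent, and that
$$v(P(f_1,\dots,f_n))=v(I)\cdot\operatorname{ord}_0P\tag{2.1}$$
for every polynomial $P$ over $K$. Let $\partial_i=\partial/\partial f_i$, for $i\le n$, be the corresponding $K$-derivations of $K(X)$. By (2.1) and Lemma 2.1, each $f_i\partial_i$ is logarithmic for $v$. Hence $v(\partial_if_j)\ge0$ for all $j$. We can thus define an $R$-linear map
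$$\Phi:R^N\to\bigoplus_v(\mathcal O_v/I\mathcal O_v)^{c},\qquad (g_1,\dots,g_N)\mapsto\Big(g_j-\sum_{i\le n}g_i\,\partial_if_j\Big)_{j>n}.$$
Its restriction to $0\oplus R^c$ has kernel $\overline I^{\oplus c}$. Therefore
$$\dim_K\operatorname{im}\Phi\ge c\deg\overline Z.\tag{2.2}$$

Let $u_1,\dots,u_N\in V\otimes K$ be arbitrary. There is a $k$-derivation $D$ of $K$ such that, acting on coefficients, $Dl_0=0$ and $Dl_i=u_i$. Extend $D$ to $K(X)$ so that it kills $k(X)$. Then $Df_i=u_i/l_0-Dy_i$.

The derivation $\widetilde D=D-\sum_{i\le n}(Df_i)\partial_i$ kills $f_1,\dots,f_n$, so it acts coefficientwise on $K[f_1,\dots,f_n]$. By (2.1) and Lemma 2.1 it is logarithmic for every $v$. Thus $v(\widetilde Df_j)\ge v(I)$, which says that $\Phi(Df_1,\dots,Df_N)=0$. That is,
$$\Phi(u_1/l_0,\dots,u_N/l_0)=\Phi(Dy_1,\dots,Dy_N)\in\Phi(K^N).$$

So $\Phi(K^N)$ is stable under multiplication by all functions $u/l_0$. These generate $R$ as an algebra, so $\operatorname{im}\Phi=\Phi(K^N)$. By (2.2), $c\deg\overline Z\le n+c$. ∎

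### 2.2. From the integral closure to the ideal

**Proposition 2.2.** *Let $(R,\mathfrak m)$ be the local ring of a smooth $n$-fold over $K$ at a closed point. Let $I$ be $\mathfrak m$-primary, and put $\ell=\operatorname{length}R/\overline I$. Then $\mathfrak m^\ell\subset I$.*

*Proof.* By Skoda's theorem, the multiplier ideal $\mathcal J(I^n)$ is contained in $I$ [L2, Thm. 9.6.21]. So it suffices to prove
$$\ell\,v(\mathfrak m)+A(v)>n\,v(I)\tag{2.3}$$
for every divisorial valuation $v$ centred at $\mathfrak m$. Here $A(v)$ is the log discrepancy.

Put $a=v(I)$ and $b=v(\mathfrak m)$, and fix $x_1$ with $v(x_1)=b$. Complete it to a regular system of parameters $x_1,\dots,x_n$ maximizing $\sum w_i$, where $w_i=\min(a,v(x_i))$. A normal crossing divisor is log canonical, so $A(v)\ge\sum w_i$.

We claim that $1$ and the monomials $x_1^jx_i$ with $j\ge0$ and $jb+w_i<a$ are linearly independent modulo $\{g:v(g)\ge a\}$.

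Suppose not. The terms of least value in a relation form a sum $\sum_{i\in S}c_ix_1^{j_i}x_i$, with all $c_i\neq0$ and $|S|\ge2$, whose value exceeds the common value of its terms. Choose $i_0\in S$ with $j_{i_0}$ least, that is, with $w_{i_0}$ greatest. Since $w_1$ is minimal among the $w_i$, we can take $i_0\ne1$. Replace $x_{i_0}$ by $\sum_{i\in S}c_ix_1^{j_i-j_{i_0}}x_i$. This gives a regular system of parameters with larger $\sum w_i$, a contradiction.

Since $\overline I\subset\{g:v(g)\ge a\}$, the claim gives
$$(\ell-1)b\ge\sum_i(a-w_i)\ge na-A(v).$$
This proves (2.3). ∎

*Proof of Theorem 3(2).* Let $\ell_p$ be the length of $\overline Z$ at $p$. By Proposition 2.2, $\mathfrak m_p^{\ell_p}$ kills $\mathcal O_{Z,p}$. Choose linear forms $h_p$ vanishing at $p$ and at no other point of $Z$. The products of $\prod_{q\ne p}h_q^{\ell_q}$ with forms of degree $\ell_p-1$ span $\mathcal O_{Z,p}$ and vanish on the other components. So forms of degree $\sum\ell_p-1$ surject onto $\mathcal O_Z$. Hence $\operatorname{reg}Z\le\deg\overline Z\le n/c+1$. ∎

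*Proof of Theorem 3(3).* Fix $p\in Z$. Let $J\subset K[t_1,\dots,t_n]$ be the ideal of initial forms of $\overline I$ at $p$. Its colength is $\ell_p\le n+1$. If $J_a$ defines an affine cone of dimension $j$, Noether normalization gives $\binom{a+j}{j}\le n+1$. So $J_3$ defines a cone of dimension at most $(6n)^{1/3}$, and $J_{n+1}$ defines the origin. By Mather's corank bound [BE, Thm. 2.1], $J_1$ defines a linear space of dimension at most $\sqrt n$.

Thus $J$ contains a regular sequence of length $n$ consisting of linear forms, at most $\sqrt n$ cubics, and at most $(6n)^{1/3}$ forms of degree $n+1$. Lifting it to $\overline I$ gives
$$\operatorname{length}\mathcal O_{Z,p}\le\operatorname{mult}_p(I)=\operatorname{mult}_p(\overline I)\le3^{\sqrt n}(n+1)^{(6n)^{1/3}}.$$
Finally, $Z$ has at most $n+1$ points. ∎

## 3. The bound with an additive constant

We use two standard facts. First, exterior powers of a $0$-regular vector bundle on projective space are $0$-regular [L2, §1.8]. The second follows by splitting a complex into short exact sequences; compare [L2, Appendix B].

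**Lemma 3.1.** *Let $\cdots\to L_1\to L_0\to\mathcal F\to0$ be a complex of coherent sheaves on $\mathbf P^m$, with $L_0\to\mathcal F$ surjective outside a finite set. Let $q\ge1$. Suppose that $H^{q+i}(L_i)=0$ for all $i$, and that the homology at $L_i$ has support of dimension at most $1$ for $i<m-q$. Then $H^q(\mathcal F)=0$.*

Hypersurfaces satisfy (EG), so assume $e\ge2$ and $n\ge3$. Extend scalars to $K$. Let $\pi:X\to P=\mathbf P^{n+1}$ be the generic projection. It is birational onto a hypersurface $X'$ of degree $d$. Write $V=\langle l_0,\dots,l_{n+1}\rangle\oplus U$, so that $\dim U=e-1$.

By Theorem 3, forms of degree $n$ generate $\pi_*\mathcal O_X(n)$, and the fibres of this sheaf have dimension at most $\mu$. At a given point, the $(\mu+n)$-tuples of forms that fail to generate have codimension at least $n+1>\dim X'$. So $\mu+n$ general forms of degree $n$ generate everywhere. Together with $1$, $U$ and $S^2U$, they give an exact sequence
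$$0\to E\to F\to\pi_*\mathcal O_X\to0,\tag{3.1}$$
where
$$F=\mathcal O\oplus (U\otimes\mathcal O(-1))\oplus (S^2U\otimes\mathcal O(-2))\oplus\mathcal O(-n)^{\mu+n}.$$

The sheaf $E$ is locally free, because $\pi_*\mathcal O_X$ is Cohen–Macaulay of codimension one. Let $\rho$ be its rank, and put $G=E^*(-2)$. Then
$$c_1(G)=d-2-(e-1)+(n-2)(\mu+n)=d-e-1+C(n).$$

**Lemma 3.2** (after [L1]). *The bundle $G$ is $0$-regular, and*
$$\operatorname{reg}X\le d-e+1+C(n)+\operatorname{reg}\textstyle\bigwedge^{\rho-1}G.$$

*Proof.* By Serre duality, the first claim says that $H^j(E(1-j))=0$ for $0\le j\le n$. For $j=0$ this is nondegeneracy of $X$, and for $j=1$ it is connectedness. For $j\ge2$ the group equals $H^{j-1}(\mathcal O_X(1-j))$, which vanishes by Kodaira's theorem.

Suppose $E$ is $m$-regular. Then (3.1) shows that forms of degree $m-1$ surject onto $H^0(\mathcal O_X(m-1))$, and that $H^i(\mathcal O_X(m-1-i))=0$ for $i>0$. So $\operatorname{reg}X\le\operatorname{reg}E$. Now use $E\cong(\bigwedge^{\rho-1}G)(-c_1(G)-2)$. ∎

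Since $\bigwedge^{\rho-1}G$ is $0$-regular, **Theorem 2 follows.** The next statement is what will remove the constant.

**Proposition 3.3.** *Suppose there is a map $\mathcal O(1)^h\to G$, with $h\geq1$, that is injective on fibres outside a finite set. Then $\operatorname{reg}X\le d-e+2+C(n)-h$.*

*Proof.* We show by induction that $\bigwedge^{\rho-h+j}G$ is $(-j)$-regular for $0\le j<h$. The case $j=0$ is known. For $j\ge1$, put $q=\rho-h+j$ and $\mathcal A=\mathcal O(1)^h$. Consider the Koszul complex
$$\cdots\to S^2\mathcal A\otimes\textstyle\bigwedge^{q-2}G\to\mathcal A\otimes\bigwedge^{q-1}G\to\bigwedge^qG\to0.$$
Outside a finite set it resolves $\bigwedge^q(G/\mathcal A)=0$, so it is exact there. For $i\ge1$, the term $S^i\mathcal A\otimes\bigwedge^{q-i}G$ has regularity at most $-i-\max(j-i,0)\le-j$. Lemma 3.1 completes the induction. Now take $j=h-1$ and apply Lemma 3.2. ∎

## 4. Scrolls

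We prove Theorem 1(a). By [GLP] we may assume $n\ge2$. Let $X=\mathbf P(\mathcal E)$ over a curve $B$ of genus $g$, and put $m=d-e+1$. We have $\operatorname{reg}\mathcal O_X\le m-1$ by [KP, Thm. B]. So it suffices to show that $S^tV\to H^0(B,S^t\mathcal E)$ is onto for $t=m-1$.

**Step 1: an auxiliary line bundle** (as in [GLP]). The bundle $M=\ker(V\otimes\mathcal O_B\to\mathcal E)$ has rank $e+1$, degree $-d$ and no sections. Its dual is globally generated and nontrivial, so it has a nonzero section vanishing somewhere. Saturating and repeating on the quotient, we filter $M^*$ by line bundles of positive degree. Thus $\bigwedge^2M$ is filtered by line bundles of degree at least $-m$.

Let $A$ be a general line bundle of degree $g-1+m$. Then $H^1(\bigwedge^2M\otimes A)=0$ and $h^0(A)=m$. Moreover $A$ is very ample. For $m\ge4$ this is Halphen's theorem. For $m\le3$, Castelnuovo's bound on a curve section gives $g\le m-2$, so $\deg A\ge2g+1$. Embed $B\subset\mathbf P^{m-1}$ by $A$.

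**Step 2: bilinear equations.** In $B\times\mathbf P^r$, the Koszul complex of $M\boxtimes\mathcal O(-1)\to\mathcal O$ resolves $\mathcal O_X$. Twist it by $A$ and push forward to $\mathbf P^r$. With $H=H^0(M\otimes A)$, Step 1 gives an exact sequence
$$H\otimes\mathcal O(-1)\to H^0(A)\otimes\mathcal O\to A_X\to0,$$
where $A_X$ is the pullback of $A$ to $X$. So the bilinear forms in $H$ cut out $\mathbf P(A_X)\cong X$ as a subscheme of $\mathbf P^{m-1}\times\mathbf P^r$.

Now read the same forms on the other factor. On $\mathbf P^{m-1}$, put
$$\mathcal G=\operatorname{coker}\big(H\otimes\mathcal O(-1)\to V\otimes\mathcal O\big).$$
Then $\mathbf P(\mathcal G)=X=\mathbf P(\mathcal E)$ as schemes. In particular $\mathcal G$ is supported on $B$, and the surjection $\mathcal G\to\mathcal E$ is an isomorphism on fibres.

**Step 3: $S^t\mathcal G=S^t\mathcal E$.** Work over the local ring $\mathcal O$ of $\mathbf P^{m-1}$ at a point of $B$. The ideal $\mathfrak b$ of $B$ has $m-2$ generators, and $\mathcal G=\mathcal O^n/\mathcal N$ with $\mathcal N\subset\mathfrak b\,\mathcal O^n$. The kernel of $\operatorname{Sym}\mathcal G\to\operatorname{Sym}\mathcal E$ is the graded module $Q=\mathfrak b[y_1,\dots,y_n]/(\mathcal N)$. By Step 2 it vanishes in high degrees.

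So $Q\otimes_{\mathcal O}k$ is a $k[y]$-module of finite length, with $m-2$ generators in degree $0$ and linear relations. Such a module vanishes in degrees $\ge m-2$, as one sees from the exact Buchsbaum–Rim complex of its presentation on $\mathbf P^{n-1}$. Nakayama's lemma gives $Q_t=0$.

**Step 4.** On $\mathbf P^{m-1}$, consider the Koszul complex with terms
$$C_i=\textstyle\bigwedge^iH\otimes S^{t-i}V\otimes\mathcal O(-i),\qquad 0\le i\le t.$$
Its zeroth homology is $S^t\mathcal G$. Off the curve $B$ it is exact in degrees less than $t$. Let $\mathcal F$ be the image of $C_1\to C_0$. Apply Lemma 3.1 on $\mathbf P^{m-1}$ with $L_i=C_{i+1}$ and $q=1$. Since $t=m-1$, it gives $H^1(\mathcal F)=0$. Hence $S^tV\to H^0(S^t\mathcal G)=H^0(S^t\mathcal E)$ is onto. ∎

## 5. Large codimension

Keep the notation of Section 3. Fix $h\ge1$, and put $s=n+h+2$ and $\nu=n+1+n\mu$.

**Theorem 5.1.** *Suppose that $n\ge3$, that $X$ is not a scroll, and that*
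$$e\ge\mu+s^2(\nu s+1).\tag{5.1}$$
*Then there is a map $\mathcal O(1)^h\to G$ that is injective on fibres outside a finite set.*

Taking $h=C(n)+1+t$ and applying Proposition 3.3 proves Theorem 1(b), with $e_0(n,t)$ the right side of (5.1). Together with Section 4 and the known cases $n\le2$, this proves Theorem 1. It remains to prove Theorem 5.1, whose hypotheses we assume from now on.

### 5.1. Results used

**(A) Adjunction** [BS, §7.2]. If $n\ge3$, $e\ge2$ and $X$ is not a scroll, then $\omega_X(n-1)$ is nef.

**(Z) Zak's theorem** [Z]. The secant variety of $X$ has dimension at least $\min(r,\frac32n+1)$. For us this is at least $n+3$.

**(T) General position** (see [CC, Prop. 2.6]). Let $Y$ be irreducible and nondegenerate of codimension $\epsilon$. The span of at most $\epsilon$ general points of $Y$ contains no other point of $Y$. Any $\epsilon+1$ points of a general zero-dimensional linear section of $Y$ are independent.

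**(N) Noma's classification** [N1, N3]; see also [I] and [KP, §§2.3, 2.5]. Call $v\in\mathbf P^r$ a *Segre point* if, for general $p\in X$, the line $vp$ contains a point of $X$ other than $v$ and $p$. Suppose $e\ge2$ and $X$ is not a scroll. Then all but finitely many Segre points lie on finitely many lines, and for each such line $\Theta$, the variety $X$ is a *Roth variety with vertex $\Theta$*.

This means the following. There is a bundle $\mathcal E=\mathcal O^2\oplus\bigoplus_{i=1}^{n-1}\mathcal O(a_i)$ on $\mathbf P^1$ with all $a_i\ge1$. Writing $\varphi:S=\mathbf P(\mathcal E)\to\mathbf P^1$, the variety $X$ is a divisor in $|\mathcal O_S(b)\otimes\varphi^*\mathcal O(1)|$ for some $b\ge2$. It is embedded by a subspace $V\subset H^0(\mathcal E)$, and $\Theta$ is the image of $\mathbf P(\mathcal O^2)$.

### 5.2. Adjoint sections

**Lemma 5.2.** $h^0(\omega_X(n-1))\ge(d-5)/4\ge h$.

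*Proof.* Let $X_2$ be a general surface section, with canonical class $K_2$, hyperplane class $H$ and sectional genus $g$. Put $\chi=\chi(\mathcal O_{X_2})$. By Kodaira vanishing, $H^0(\omega_X(n-1))$ surjects onto $H^0(K_2+H)$, which has dimension $\chi+g-1$.

If $X_2$ has nonnegative Kodaira dimension, then $\chi\ge0$ and $g-1\ge d/2$. Otherwise $\chi\le1$ and $K_2^2\le8\chi+1$. Then (A) gives
$$0\le(K_2+H)^2=K_2^2+4(g-1)-d\le4(\chi+g-1)+5-d.$$
The last inequality of the lemma follows from $d>e$ and (5.1). ∎

Dualizing (3.1) gives
$$0\to F^*(-3)\to G(-1)\to\pi_*\omega_X(n-1)\to0.$$
Since $H^1(F^*(-3))=0$, we can fix a $K$-linear lifting $\sigma\mapsto\tilde\sigma$ of global sections. Each $h$-dimensional subspace $W\subset H^0(\omega_X(n-1))$, *defined over $k$*, then gives a map
$$\alpha_W:W\otimes\mathcal O(1)\to G.$$
We will show that a general $W$ satisfies Theorem 5.1.

Fix $y\in P(K)$. Let $L$ be the generic line through $y$, and let $K'$ be an algebraic closure of its field of definition $K(L)$. Let $\Sigma$ be the centre of $\pi$. Let $\Sigma\subset\Lambda\subset\Lambda'$ be the linear spaces in $\mathbf P^r$ lying over $y$ and over $L$. Write
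$$\Lambda'=\{x_1=\dots=x_n=0\}\cong\mathbf P^e,\qquad\Lambda=\Lambda'\cap\{x_0=0\},$$
with $x_1,\dots,x_n$ defined over $k(\Lambda')$.

Decompose the finite scheme $X\cap\Lambda'$ as $Z^0\sqcup Z'$, where $Z^0$ is the part lying over $y$. Linear spans will be taken as vector spaces. We record four facts.

1. A point $p\in Z'$ determines $L$ over $K$, so $p$ is a generic point of $X$ over $K$. In particular $Z'$ is reduced, and $L$ meets $X'$ transversally at $\pi(p)$.

2. The scheme $Z^0$ is locally defined by $n$ generic combinations of the equations of $\pi^{-1}(y)$. These generate a minimal reduction. So $Z^0$ is a local complete intersection, of length at most $\mu$ by Theorem 3(3).

3. The scheme $Z^0\sqcup Z'$ spans $\Lambda'$. Indeed, (3.1) stays exact on $L$, and $H^0(E|_L(1))=0$ because $G$ is globally generated.

4. The space $\Sigma$ is generic over $k$, and $L$ has transcendence degree $n$ over $K$. So the closure over $k$ of the flag $(\Sigma,\Lambda,\Lambda')$ has codimension at most $n+1$ in its flag variety. Consequently
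$$\operatorname{trdeg}_kk(\Lambda')\ge n(e+1)-(n+1),\qquad\operatorname{trdeg}_{k(\Lambda')}k(\Lambda,\Lambda')\ge e-n-1.\tag{5.2}$$

**Lemma 5.3.** *Suppose $\tilde\sigma$ vanishes at $y$. Let $u,w$ be linear forms, with $u|_{Z^0}=0$. Then*
$$\sum_{p\in Z'}c_p\frac{u(p)}{x_0(p)}=0,\qquad\text{where}\quad c_p=\operatorname{Res}_p\frac{\sigma w}{x_1\cdots x_n}.$$

*Proof.* The map $\tilde\sigma:E\to\mathcal O(-3)$ extends to $F$ with a simple pole along $X'$. Evaluate it on $uw\in S^2V=H^0(F(2))$. We obtain a section $\eta$ of $\omega_P(X')(n+1)$ whose Poincaré residue on the smooth locus of $X'$ is $\sigma uw$.

Since $uw$ vanishes on $Z^0$, its restriction to $L$ is a section of $E|_L(2)$ near $y$. Hence $\eta|_L$ is regular at $y$ and vanishes there. The residue of $\eta/(x_0x_1\cdots x_n)$ along $L$ is therefore a rational $1$-form on $L$ that is regular at $y$. Its poles lie among the points $\pi(p)$, for $p\in Z'$. Up to a common sign, its residues there are $c_pu(p)/x_0(p)$. Apply the residue theorem. ∎

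For points in general position, such a relation cannot hold for a large family of forms $x_0$.

**Lemma 5.4.** *Let $k_1\subset K'$ be algebraically closed, and let $T_0\subset T$ be finite-dimensional vector spaces over $k_1$. Let $p_1,\dots,p_m\in T$, with $m\ge\kappa+2$, be such that any $\kappa+2$ of them are independent modulo $T_0$. Let $c_i\in k_1^*$. Let $x\in T^*\otimes K'$ be nonzero on each $p_i$, and suppose*
$$\operatorname{trdeg}_{k_1}k_1([x])\ge\dim T-1-\kappa\ge1.$$
*Then $\sum c_iu(p_i)/x(p_i)\ne0$ for some $u\in T^*$ vanishing on $T_0$.*

*Proof.* Let $\mathcal B$ be the closure over $k_1$ of the point $[x]$. It has positive dimension and codimension at most $\kappa$. If all the sums vanish at $x$, they vanish identically on $\mathcal B$.

Regard the $p_i$ as linear forms on $T^*$, and let $\mathcal D$ be a component of $\mathcal B\cap\{p_1=0\}$. It has codimension at most $\kappa+1$. So the $p_i$ vanishing on $\mathcal D$ span a space of dimension at most $\kappa+1$. There are thus at most $\kappa+1$ of them, and they are independent modulo $T_0$.

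Choose $u$ vanishing on $T_0$ and on all of these except $p_1$, with $u(p_1)\ne0$. In the resulting identity, the term with $i=1$ has a pole along $\mathcal D$. All other terms are regular at the generic point of $\mathcal D$. This is a contradiction. ∎

### 5.3. General position

The point $y$ is arbitrary, so the usual uniform position theorem does not apply to $Z'$. We prove a substitute.

**Lemma 5.5.** *If $\Lambda$ contains no Segre point, then $\operatorname{Aut}(K'/K(L))$ is $2$-transitive on $Z'$.*

*Proof.* Let $\mathcal J$ be the $\mathbf P^1$-bundle of secant lines over the blow-up of $X\times X$ along the diagonal. Let $\zeta:\mathcal J\to\mathbf P^r$ be the natural map. By (Z), its image has dimension greater than $\operatorname{codim}\Sigma=n+2$. By Bertini's theorems, $\zeta$ is transverse to $\Sigma$ and $\zeta^{-1}(\Sigma)$ is irreducible.

So $\zeta^{-1}(\Lambda)$ is smooth of dimension $n$ along $\zeta^{-1}(\Sigma)$. Hence exactly one of its components, say $\mathcal T$, meets $\zeta^{-1}(\Sigma)$. Every other component maps into the affine space $\Lambda\setminus\Sigma$, and hence to a single $K$-point.

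Take distinct $p,p'\in Z'$, and let $z$ be the point where their line meets $\Lambda$. Then $(p,p',z)\in\zeta^{-1}(\Lambda)$. Since $p$ is generic over $K$, if $z$ were a $K$-point it would be a Segre point. So $(p,p',z)$ lies on $\mathcal T$, and it is a generic point of $\mathcal T$ over $K$.

Any two ordered pairs therefore generate $K$-isomorphic fields. The isomorphism fixes $L=\langle y,\pi(p)\rangle$, so it extends to an automorphism of $K'$ over $K(L)$. ∎

**Lemma 5.6.** *If $\Lambda$ contains no Segre point, then any $s$ points of $Z'$ are independent modulo the span $T_0$ of $Z^0$.*

*Proof.* Let $\Gamma$ be the permutation group of $Z'$ given by Lemma 5.5. It preserves linear dependence modulo $T_0$. By facts 2 and 3 and by (5.1), the rank $R$ of $Z'$ modulo $T_0$ satisfies
$$R\ge e+1-\mu>s^2(\nu s+1).$$

A subspace $T\supset T_0$ with $\dim T/T_0=j$ contains at most a fraction $j/R$ of the points of $Z'$. To see this, take a basis of $R$ points and average over its $\Gamma$-translates, each of which has at most $j$ points in $T$. It follows that a random pair of distinct points of $Z'$ is dependent modulo $T$ with probability at most $(2j+1)/R$.

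Suppose that $\Xi\subset Z'$ has $s$ elements and is dependent modulo $T_0$. For $j\le\nu s$ we have $\binom s2(2j+1)<R$. So $2$-transitivity gives:

$(*)$ *If $\dim T/T_0\le\nu s$, then some translate of $\Xi$ is pairwise independent modulo $T$.*

We now construct increasing subspaces $T_i$ of the affine cone over $\Lambda'$, for $0\le i\le\nu+1$, with $\dim T_i/T_0\le is$. Each will be defined over an algebraically closed field $k_i\subset\overline{k(\Lambda')}$. Put
$$\delta_i=n(e+1-\dim T_i)-\operatorname{trdeg}_{k_i}k_i(\Lambda').$$
The first term is the dimension of the Grassmannian of codimension-$n$ spaces containing $T_i$. Hence $\delta_i\ge0$.

Take $k_0=\overline{k(Z^0)}$. Since $Z^0$ is a local complete intersection, the tangent space to the Hilbert scheme of $X$ at $Z^0$ has dimension at most $n\mu$. So $\operatorname{trdeg}_kk_0\le n\mu$, and (5.2) gives $\delta_0\le\nu$.

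Given $T_i$ with $i\le\nu$, choose a translate $\Xi'$ as in $(*)$. Choose $\Xi''\subset\Xi'$ forming a basis of its span modulo $T_i$. Put
$$T_{i+1}=T_i+\langle\Xi''\rangle,\qquad k_{i+1}=\overline{k_i(\Xi'')}.$$
Let $Y_i$ be the closure of the projection of $X$ from $T_i$. It is irreducible and nondegenerate, of codimension at least $e-\dim T_i\ge s$. The set $\Xi'$ maps injectively to a dependent subset of $Y_i$. So the span of the image of $\Xi''$ contains a further point of $Y_i$.

By (T), the points of $\Xi''$ are not independent generic points of $X$ over $k_i$. That is, $\operatorname{trdeg}_{k_i}k_{i+1}<n|\Xi''|$. Therefore
$$\delta_{i+1}=\delta_i-n|\Xi''|+\operatorname{trdeg}_{k_i}k_{i+1}<\delta_i.$$
This gives $\delta_{\nu+1}<0$, a contradiction. ∎

**Proposition 5.7.** *If $\Lambda$ contains no Segre point, then $\alpha_W$ is injective at $y$, for every $W$.*

*Proof.* Suppose $0\ne\sigma\in W\otimes K$ and $\tilde\sigma(y)=0$. Put $k_1=\overline{k(\Lambda',[\sigma])}$, and scale $\sigma$ so that it is defined over $k_1$. Since $[\sigma]\in\mathbf P^{h-1}$, (5.2) shows that $[x_0|_{\Lambda'}]$ has transcendence degree at least $e-n-h$ over $k_1$.

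Take a nonzero linear form $w$ over $k$. By fact 1, each $c_p$ in Lemma 5.3 is a nonzero element of $k_1$. By Lemma 5.6, Lemma 5.4 applies to the cone $T$ over $\Lambda'$, with $\kappa=n+h=s-2$. Its conclusion contradicts Lemma 5.3. ∎

### 5.4. Roth varieties

**Proposition 5.8.** *Let $X$ be a Roth variety with vertex $\Theta$, and let $v\in\Theta(k)$. Then $\alpha_W$ is injective at $y=\pi(v)$ for some $W$.*

*Proof.* Use the notation of (N). Put $a=\sum a_i$, so that $a\ge e$. Let $f$ be the equation of $X$ in $S$.

The system $V$ has no base point on $S$. Indeed, projection from such a point would have degree $b\ge2$ on a fibre of $X\to\mathbf P^1$. So the fibres of $S$ map isomorphically onto linear spaces containing $\Theta$. Let $\Gamma_v\subset S$ be the section contracted to $v$. It meets $X$ in a single point, which is defined over $k$. The forms vanishing at $v$ generate the rank-$n$ bundle $\mathcal E_v=\ker(\mathcal E\to\mathcal O)$ corresponding to $\Gamma_v$.

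By adjunction, $\omega_X(n-1)=\mathcal O_X(b-2)\otimes\varphi^*\mathcal O(a-1)$. Fix a linear form $w$ over $k$ with $w(v)\ne0$. Take any $h$-dimensional subspace
$$W\subset w^{b-2}\,H^0(\mathbf P^1,\mathcal O(a-1)).$$
Suppose that $0\ne\sigma=w^{b-2}g\in W\otimes K$ and $\tilde\sigma(y)=0$.

The flag $\Lambda\subset\Lambda'$ is now generic over $k$ among flags through $v$. So $Z^0$ is the reduced point $v$. Projection from $v$ maps $Z'$ onto a generic linear section $Z''$ of the projected variety. By (T), any $e$ points of $Z''$ are independent. Call the fibres of $Z'\to Z''$ *blocks*.

We claim that the sum of the $c_p$ over each block is nonzero. The forms $x_1,\dots,x_n$ are generic members of a generating system of sections of $\mathcal E_v$. So their determinant has simple zeros $t_1,\dots,t_a$. Their zero scheme in $S$ is then the nodal curve $\Gamma_v\cup\ell_1\cup\dots\cup\ell_a$, where $\ell_j$ is a line in $\varphi^{-1}(t_j)$.

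The $\ell_j$ have distinct images in $\mathbf P^r$. Otherwise the plane spanned by $\Theta$ and the common image would contain curves from two different fibres of $X\to\mathbf P^1$, and these curves would meet. So each block is $X\cap\ell_j$ for a single $j$. By fact 1, this $t_j$ is not a $K$-point. Hence $w$, $g$ and $f$ are all nonzero at the node $\Gamma_v\cap\ell_j$.

Now take the residue along the nodal curve of the rational top form
$$\frac{w^{b-1}g}{f\,x_1\cdots x_n}$$
on $S$. It generates the dualizing sheaf at this node, so its restriction to $\ell_j$ has a nonzero residue there. Its other residues on $\ell_j$ are, up to a common sign, the $c_p$ of the block. The residue theorem proves the claim.

If $u(v)=0$, then $u/x_0$ is constant on each block. So Lemma 5.3 gives a relation on $Z''$ with all coefficients nonzero. Let $T$ be the cone over $\Lambda'$ modulo $v$, so that $\dim T=e$. Put $k_1=\overline{k(\Lambda',[\sigma])}$, and scale $\sigma$ to be defined over $k_1$. As a point of the dual projective space of $T$, the form $x_0$ has transcendence degree at least $e-h$ over $k_1$. This contradicts Lemma 5.4 with $T_0=0$ and $\kappa=h-1$. ∎

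### 5.5. Proof of Theorem 5.1

For each of the finitely many lines $\Theta$ in (N), choose $v\in\Theta(k)$. Injectivity of $\alpha_W$ at $\pi(v)$ is an open condition on $W$, and it is nonempty by Proposition 5.8. The $k$-points of the Grassmannian are dense over $K$. So, using Lemma 5.2, we can choose one $W$ over $k$ satisfying all these conditions.

The locus where $\alpha_W$ fails to be injective is closed. The generic centre $\Sigma$ contains no Segre point, so by Proposition 5.7 this locus lies in the image of the set of Segre points. By (N), that image lies in the union of a finite set and the lines $\pi(\Theta)$. By the choice of $W$, the locus contains none of these lines. It is therefore finite. This proves Theorem 5.1, and with it Theorem 1. ∎
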